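\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2.5cm,right=2.5cm,top=2.5cm,bottom=2.5cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\Pol}{\mathcal{P}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\OOO}{O}
\DeclareMathOperator{\trace}{trace}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title[Minimal $5$-designs on the $3$-sphere]{Classification of minimal $5$-designs on the $3$-sphere and of minimal $2$-designs on the rotation group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
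We prove that a spherical $5$-design on $\S^3$ has at least $24$ points, and that every such design with $24$ points belongs to Sali's three-parameter family of deformations of the $24$-cell. This confirms the classification that Cohn, Conway, Elkies, and Kumar proposed in 2007 on the basis of numerical experiments. A bound on Hilbert functions shows that designs with at most $24$ points are antipodal. For antipodal designs, the spectral decomposition of a reproducing kernel attaches an angle to each node, and we find a transformation that doubles all of these angles. Iterating it determines the design. We also obtain all smallest equal-weight quadratures of degree $2$ on $\SO(3)$. The proofs do not use a computer.
\end{abstract}

\keywords{Spherical designs, $24$-cell, rotation group, unitary designs, reproducing kernels, Hilbert functions}
\subjclass[2020]{Primary 05B30; Secondary 13D40, 42C15, 65D32}
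\maketitle

\section{Introduction}\label{sec:intro}
Let $\sigma$ denote the normalized surface measure on the unit sphere $\S^3\subset\R^4$. A family $X=(x_1,\ldots,x_N)$ of points on $\S^3$, with repetitions allowed, is a \emph{spherical $t$-design} if
\begin{equation}\label{eq:design}
\frac1N\sum_{j=1}^N f(x_j)=\int_{\S^3}f(x)\,{\rm d}\sigma(x)
\end{equation}
holds for all polynomials $f$ of degree at most $t$, cf.~\cite{DGS}. We study the case $t=5$, in which the $24$ vertices of the regular $24$-cell are the classical example.

The Delsarte--Goethals--Seidel bound gives $N\geq 20$. It is not attained, and $N=21$ is impossible as well, see \cite{BDN,DGS}. The numerical searches in \cite{SHC} found no $5$-design with fewer than $24$ points. To our knowledge, however, the sizes $22$ and $23$ have not been excluded. Our first task is to
\begin{quotation}
A) determine the smallest size of a spherical $5$-design on $\S^3$.
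\end{quotation}

The $24$-cell is not the only $5$-design of its size. Sali \cite{Sali} showed that it can be deformed, and Cohn, Conway, Elkies, and Kumar \cite{CCEK} described the resulting family explicitly. Identify $\R^4$ with $\C^2$ and put $\omega:=\e^{2\pi\ii/3}$. For complex numbers $a=(a_0,\ldots,a_3)$ of modulus one, the family consists of the sets
\begin{equation}\label{eq:family}
X(a):=\big\{\zeta a_kv_k : \zeta^6=1,\ k=0,\ldots,3\big\},
\end{equation}
where
\begin{equation*}
v_0:=(1,0),\qquad v_k:=\Big(\sqrt{\tfrac13},\ \sqrt{\tfrac23}\,\omega^k\Big),\quad k=1,2,3.
\end{equation*}
The computations in \cite{CCEK} indicated that there are no other $5$-designs with $24$ points. The same configurations appear in numerical work on projective designs, cf.~\cite{EW}. The second task is therefore to
\begin{quotation}
B) find all spherical $5$-designs on $\S^3$ with $24$ points.
\end{quotation}

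The corresponding question for packings has been answered. By semidefinite programming, the $24$-cell is the unique optimal spherical code of its size, see \cite{LLM}. That result does not cover B), since designs are not subject to a separation condition.

\smallskip
We solve both A) and B). The smallest size is $24$ (Corollary~\ref{cor:24}), and, up to orthogonal transformations, the sets \eqref{eq:family} are the only $5$-designs of that size (Theorem~\ref{thm:main}). No symmetry is assumed. We first show on $\S^3$ that small designs are antipodal. They then descend to the rotation group $\SO(3)\cong\S^3/\{\pm1\}$, where we classify them.

\section{Two basic examples}\label{sec:examples}
We recall the $24$-cell and then explain why its deformations \eqref{eq:family} are designs. The material of this section is due to \cite{CCEK,Sali}.

\subsection{The $24$-cell}
The normalized roots of $D_4$,
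\begin{equation*}
\tfrac1{\sqrt2}(\pm e_k\pm e_l),\qquad 1\leq k<l\leq 4,
\end{equation*}
are the vertices of the regular $24$-cell. The inner products between distinct vertices are $0$, $\pm\frac12$, and $-1$. The vertices can be split into four regular hexagons centered at the origin, and in suitable coordinates they form the set $X(1,\ii,\ii,\ii)$.

\subsection{Sali's designs}
The set $X(a)$ arises from the $24$-cell by turning each hexagon within its own plane $\C v_k$. A common rotation of all four hexagons is an isometry, so that three parameters remain. The Hermitian inner product of $v_k$ and $v_l$ has modulus $1/\sqrt3$ for $k\neq l$.

\begin{proposition}[\cite{CCEK,Sali}]\label{prop:family}
Every set $X(a)$ is a spherical $5$-design with $24$ points.
\end{proposition}
For completeness, we include the short proof in Appendix~\ref{app:examples}.

\section{The sphere $\S^3$}\label{sec:sphere}
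In this section we settle A). A reproducing kernel limits the number of nodes on linear subspaces and on quadrics. A design that is small and not antipodal would exceed these limits.

\subsection{The reproducing kernel of quadratic forms}
Let $\Pol_k$ denote the space of real homogeneous polynomials of degree $k$ on $\R^4$, so that $\dim\Pol_2=10$. For symmetric $4\times4$ matrices $A$ and $B$, the fourth moments of $\sigma$ give
\begin{equation}\label{eq:moments}
\int_{\S^3}\langle Ax,x\rangle\langle Bx,x\rangle\,{\rm d}\sigma(x)=\frac{\trace(A)\trace(B)+2\trace(AB)}{24}.
\end{equation}
The choice $B=12yy^\top-2I$ shows that the reproducing kernel of $\Pol_2\subset L_2(\S^3,\sigma)$ is
\begin{equation}\label{eq:kernel}
K(x,y)=12\langle x,y\rangle^2-2=\sum_{l=1}^{10}\phi_l(x)\phi_l(y),\qquad x,y\in\S^3,
\end{equation}
where $\phi_1,\ldots,\phi_{10}$ is any orthonormal basis of $\Pol_2$.

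We call $x_1,\ldots,x_N\in\S^3$ \emph{exact on $\Pol_4$} if \eqref{eq:design} holds for all $f\in\Pol_4$. In that case the vectors $N^{-1/2}(\phi_l(x_j))_{j=1}^N$ are orthonormal in $\R^N$. Hence,
\begin{equation}\label{eq:Pi}
\Pi:=\frac1N\big(K(x_i,x_j)\big)_{i,j=1}^N
\end{equation}
is an orthogonal projection of rank $10$ with diagonal entries $10/N$. Its range contains the all-ones vector $\mathbf 1$, because $\|x\|^2\in\Pol_2$. For $W\subset\{1,\ldots,N\}$, we use the \emph{Hilbert function}
\begin{equation*}
h_W(k):=\dim\big\{(f(x_j))_{j\in W}: f\in\Pol_k\big\}.
\end{equation*}

\begin{lemma}\label{lem:density}
Let $x_1,\ldots,x_N\in\S^3$ be exact on $\Pol_4$.
\begin{itemize}
\item[a)] Every $W\subset\{1,\ldots,N\}$ satisfies $|W|\leq\frac N{10}h_W(2)$. If equality holds, then $\langle x_i,x_j\rangle^2=\frac16$ for all $i\in W$ and $j\notin W$.
\item[b)] A two-dimensional subspace contains at most $N/4$ of the nodes. If it contains exactly $N/4$, then the orthogonal projection of every other node onto it has squared length $\frac13$.
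\end{itemize}
\end{lemma}

\subsection{Antipodality and the minimal size}
A family is \emph{antipodal} if $x$ and $-x$ occur equally often in it, for every $x\in\S^3$.

\begin{thm}\label{thm:antipodal}
Every spherical $5$-design on $\S^3$ with at most $24$ points is antipodal.
\end{thm}

The family $\pm x_1,\ldots,\pm x_n$ is a $5$-design if and only if $x_1,\ldots,x_n$ is exact on $\Pol_4$. For such families, the bound $n\geq12$ is elementary, cf.~\cite{Reznick95,Scott}, and we arrive at the answer to A).

\begin{corollary}\label{cor:24}
The smallest size of a spherical $5$-design on $\S^3$ is $24$.
\end{corollary}
Lemma~\ref{lem:density}, Theorem~\ref{thm:antipodal}, and Corollary~\ref{cor:24} are proved in Appendix~\ref{app:sphere}.

\begin{remark}
The equal weights in \eqref{eq:design} are essential. With unequal positive weights, degree $5$ can be reached with $22$ nodes, cf.~\cite{Reznick92}.
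\end{remark}

\section{The rotation group $\SO(3)$}\label{sec:SO3}
By Theorem~\ref{thm:antipodal}, task B) reduces to twelve vectors $x_1,\ldots,x_{12}\in\S^3$ that are exact on $\Pol_4$. Their signs are irrelevant, so that they represent twelve points of $\SO(3)$. We first describe their Gram matrix by twelve angles, then locate the angles, and finally recover the vectors. All proofs are collected in Appendix~\ref{app:SO3}.

\subsection{Spectral decomposition for twelve nodes}\label{sec:angles}
For twelve nodes, the projection $I-\Pi$ has rank $2$ and diagonal entries $\frac16$. Thus, $6(I-\Pi)$ is the Gram matrix of twelve unit vectors in the plane, and there are $\theta_1,\ldots,\theta_{12}\in\R$ with
\begin{equation*}
(I-\Pi)_{ij}=\tfrac16\cos(2\theta_i-2\theta_j).
\end{equation*}
Let $G:=(\langle x_i,x_j\rangle)_{i,j=1}^{12}$. According to \eqref{eq:kernel} and \eqref{eq:Pi}, we have $\Pi_{ij}=(G_{ij})^2-\frac16$. Moreover, exactness on $\|x\|^2\Pol_2$ gives $\sum_jx_jx_j^\top=3I$. We obtain
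\begin{equation}\label{eq:adm}
G^2=3G,\qquad G_{ii}=1,\qquad (G_{ij})^2=\tfrac13\sin^2(\theta_i-\theta_j)\quad\text{for } i\neq j.
\end{equation}
A real symmetric $12\times12$ matrix $G$ and a vector $\theta\in\R^{12}$ form an \emph{admissible pair} if they satisfy \eqref{eq:adm}. Then $G/3$ is an orthogonal projection of trace $4$. Consequently, $G$ is always the Gram matrix of vectors $x_1,\ldots,x_{12}\in\S^3$ with
\begin{equation}\label{eq:tight}
\sum_{j=1}^{12}x_jx_j^\top=3I.
\end{equation}
The angles matter only modulo $\pi$, and we write $z_j:=\e^{2\ii\theta_j}$.

\subsection{Doubling the angles}\label{sec:doubling}
The following observation is the main step of the classification.

\begin{proposition}\label{prop:doubling}
Let $(G,\theta)$ be admissible and define
\begin{equation*}
G'_{ij}:=3\delta_{ij}-2G_{ij}\cos(\theta_i-\theta_j).
\end{equation*}
Then $\sum_jz_j=0$, and the pair $(G',2\theta)$ is admissible. In particular,
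\begin{equation}\label{eq:powersums}
\sum_{j=1}^{12}z_j^{2^k}=0,\qquad k=0,1,2,\ldots.
\end{equation}
\end{proposition}
In the language of frames, cf.~\cite{Waldron}, the vectors $x_j\otimes(\cos\theta_j,\sin\theta_j)$ form a tight frame for $\R^8$, and $G'$ is the Gram matrix of its Naimark complement, which lives in dimension $12-8=4$ again.

We call a set of three indices a \emph{triangle} if the associated numbers $z_j$ are the vertices of an equilateral triangle.

\begin{proposition}\label{prop:triangles}
For every admissible pair, $\{1,\ldots,12\}$ can be partitioned into four triangles.
\end{proposition}
The conditions \eqref{eq:powersums} alone would also allow the union of a regular pentagon and a regular heptagon. We exclude this case by Galois conjugation.

\subsection{The classification}\label{sec:class}
The three vectors of a triangle have inner products $\pm\frac12$, but they need not be coplanar. Both possibilities occur in the $24$-cell. One coplanar triangle is enough for us.

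\begin{proposition}\label{prop:coplanar}
For every admissible pair, there is a triangle whose vectors span a two-dimensional subspace.
\end{proposition}

This plane determines the structure of the other nine vectors, which completes B).

\begin{thm}\label{thm:main}
A family of $24$ points on $\S^3$ is a spherical $5$-design if and only if it is the image of one of the sets $X(a)$ in \eqref{eq:family} under an orthogonal transformation.
\end{thm}

A finite family in $\SO(3)$ is a \emph{$2$-design} if its average agrees with the Haar integral for all polynomials of degree at most $2$ in the matrix entries. These are the equal-weight quadratures of degree $2$ on $\SO(3)$, cf.~\cite{GP}. Under $\SO(3)\cong\mathrm{PU}(2)$, they are the unitary $2$-designs for one qubit, cf.~\cite{GAE,Scott}.

\begin{corollary}\label{cor:SO3}
The smallest $2$-designs in $\SO(3)$ have twelve elements. Twelve rotations form a $2$-design if and only if they, or their inverses, can be listed as
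\begin{equation}\label{eq:cosets}
R_kC^m,\qquad k=0,\ldots,3,\quad m=0,1,2,
\end{equation}
where $C$ is a rotation by $2\pi/3$ about a unit vector $e$, and $R_0e,\ldots,R_3e$ are the vertices of a regular tetrahedron.
\end{corollary}

\section{Energy minimization on $\S^3$}\label{sec:energy}
An $N$-point subset of a sphere is \emph{universally optimal} if it minimizes $\sum_{i\neq j}f(\langle x_i,x_j\rangle)$ for every absolutely monotonic function $f$ on $[-1,1)$, cf.~\cite{CK}. It is proved in \cite{CCEK} that the $24$-cell is not universally optimal. The numerical evidence for Theorem~\ref{thm:main} led the authors to conjecture the following statement.

\begin{corollary}[\cite{LLM}]\label{cor:universal}
There is no universally optimal set of $24$ points on $\S^3$.
\end{corollary}
This was established in \cite{LLM} by means of a computer-generated semidefinite programming certificate. With Theorem~\ref{thm:main} at hand, it also follows along the lines envisaged in \cite{CCEK}, see Appendix~\ref{app:energy}.

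\appendix
\section{Proofs for Section \ref{sec:examples}}\label{app:examples}
\begin{proof}[Proof of Proposition~\ref{prop:family}]
Let $f$ have degree at most $5$. On the circle $\varphi\mapsto\e^{\ii\varphi}v_k$, it is a trigonometric polynomial of degree at most $5$. Its average over any inscribed regular hexagon thus equals its average over the circle. We may therefore replace $f$ by
\begin{equation*}
\tilde f(w):=\frac1{2\pi}\int_0^{2\pi}f(\e^{\ii\varphi}w)\,{\rm d}\varphi,\qquad w\in\C^2,
\end{equation*}
on both sides of \eqref{eq:design}. The function $\tilde f$ is a linear combination of monomials $w^\alpha\overline w^\beta$ with $|\alpha|=|\beta|\leq2$. On $\S^3$ it is hence a polynomial of degree at most $2$ in the Hopf map
\begin{equation}\label{eq:hopf}
H(w):=\big(|w_1|^2-|w_2|^2,\ 2\overline{w_1}w_2\big)\in\S^2\subset\R\times\C.
\end{equation}
The map $H$ sends $\sigma$ to the uniform measure on $\S^2$. It sends $v_0,\ldots,v_3$ to $(1,0)$ and $(-\frac13,\frac{2\sqrt2}3\omega^k)$, $k=1,2,3$. These are the vertices of a regular tetrahedron, which is a $2$-design on $\S^2$.
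\end{proof}

\section{Proofs for Section \ref{sec:sphere}}\label{app:sphere}
\begin{proof}[Proof of Lemma~\ref{lem:density}]
a) By \eqref{eq:kernel}, the principal submatrix $\Pi_W$ of $\Pi$ has rank $h_W(2)$. Its eigenvalues lie in $[0,1]$, and its trace is $10|W|/N$. This proves the inequality. If equality holds, then $\Pi_W^2=\Pi_W$. Comparing diagonal entries with those in $\Pi^2=\Pi$, we find $\Pi_{ij}=0$ for $i\in W$ and $j\notin W$.

b) Let $P$ be the orthogonal projection onto the subspace. We apply \eqref{eq:moments} with $A=B=3P-I$, where $\trace(A)=2$ and $\trace(A^2)=10$, and obtain
\begin{equation*}
\sum_{j=1}^N\big(3\|Px_j\|^2-1\big)^2=N.
\end{equation*}
Each node in the subspace contributes $4$ to this sum, and both claims follow.
\end{proof}

The proof of Theorem~\ref{thm:antipodal} uses the following special cases of Macaulay's bound and of Gotzmann's persistence theorem, see \cite[Theorems~4.2.10 and~4.3.3]{BH}. Let $J$ be a homogeneous ideal in a polynomial ring $\mathcal R$ over $\C$, and put $d_k:=\dim(\mathcal R/J)_k$.
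\begin{itemize}
\item[(M1)] If $k\geq1$ and $d_k\leq k$, then $d_{k+1}\leq d_k$.
\item[(M2)] If $d_3=4$, then $d_4\leq5$.
\item[(G)] If $J$ is generated by cubics, $d_3=4$, and $d_4=5$, then $d_k=k+1$ for all $k\geq3$.
\end{itemize}
Inequality \eqref{eq:CB} below is the usual Cayley--Bacharach inequality, cf.~\cite{EGH}. The passage from maximal growth to a common factor in Case~1 goes back to \cite{BGM}.

\begin{proof}[Proof of Theorem~\ref{thm:antipodal}]
Suppose that $x_1,\ldots,x_N$ is a $5$-design with $N\leq24$ that is not antipodal. We have $\sum_jf(x_j)=0$ for all $f\in\Pol_5$. After canceling antipodal pairs and collecting repeated points, a nontrivial linear relation remains among the evaluations of $\Pol_5$ at pairwise nonproportional nodes. Choose a minimal dependent subfamily of these evaluations, with index set $Z$. Then
\begin{equation}\label{eq:relation}
\sum_{j\in Z}\gamma_jf(x_j)=0,\qquad f\in\Pol_5,
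\end{equation}
with all $\gamma_j\neq0$, and $h:=h_Z$ satisfies $h(5)=|Z|-1$. Among at most six pairwise nonproportional vectors, each can be separated from the others by a product of five linear forms. Hence $|Z|\geq7$, and Lemma~\ref{lem:density}\,b) implies $h(1)\geq3$.

By \eqref{eq:relation}, the vectors $(\gamma_jf(x_j))_{j\in Z}$ with $f\in\Pol_k$ are orthogonal to the vectors $(g(x_j))_{j\in Z}$ with $g\in\Pol_{5-k}$. Therefore,
\begin{equation}\label{eq:CB}
h(k)+h(5-k)\leq|Z|.
\end{equation}
Put $d_k:=h(k)-h(k-1)$. Since $|Z|=h(5)+1$, the cases $k=1$ and $k=2$ read
\begin{equation}\label{eq:CB2}
3\leq h(1)\leq d_5+1,\qquad h(2)\leq d_4+d_5+1.
\end{equation}
Combining \eqref{eq:CB} for $k=2$ with Lemma~\ref{lem:density}\,a), we also get
\begin{equation}\label{eq:d3}
2h(2)+d_3\leq|Z|\leq\tfrac{12}5h(2),\qquad\text{so that}\qquad d_3\leq\tfrac25h(2)\leq4.
\end{equation}

Let $\mathcal I$ be the homogeneous ideal of the points $[x_j]$, $j\in Z$, in complex projective $3$-space. Let $\mathcal V$ be the common zero set of its cubic part $\mathcal I_3$. Choose a linear form $\ell$ that vanishes at none of these points and does not vanish identically on any irreducible component of $\mathcal V$. Then $\ell$ is not a zero divisor modulo $\mathcal I$. If $\mathcal R$ denotes the coordinate ring of the plane $\{\ell=0\}$ and $J$ the image of $\mathcal I$ in $\mathcal R$, then $d_k=\dim(\mathcal R/J)_k$. Thus, (M1) and (M2) apply to our numbers $d_k$.

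\medskip
\emph{Case 1: $d_3=4$.} From \eqref{eq:d3} we infer $h(2)=10$ and $|Z|=N=24$. By \eqref{eq:CB2}, we have $d_4+d_5\geq9$. If $d_4\leq4$, then (M1) would give $d_5\leq4$. Hence $d_4=5$ by (M2).

Let $J'\subset J$ be the ideal generated by $J_3$. The ring $\mathcal R/J'$ has dimension $4$ in degree $3$. Its dimension in degree $4$ is at least $d_4=5$, and so it equals $5$ by (M2). According to (G), its Hilbert polynomial is $k+1$. This means that $\mathcal V\cap\{\ell=0\}$ contains a curve. By the choice of $\ell$, the set $\mathcal V$ contains a surface.

Consequently, the elements of $\mathcal I_3$ have a nonconstant greatest common divisor $g$. We may take $g$ real, because $\mathcal I_3$ is invariant under complex conjugation. We have $\dim\mathcal I_3=20-h(3)=6$, whereas the cubic multiples of a form of degree at least $2$ span at most four dimensions. Therefore, $g$ is linear and $\mathcal I_3=g\,\mathcal Q$ for a six-dimensional space $\mathcal Q$ of quadratic forms.

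Split $Z$ into $Z_0:=\{j:g(x_j)=0\}$ and $Z_1:=Z\setminus Z_0$. The nodes of $Z_0$ lie in a three-dimensional subspace, so that $h_{Z_0}(2)\leq6$. The space $\mathcal Q$ vanishes at the nodes of $Z_1$, so that $h_{Z_1}(2)\leq4$. Lemma~\ref{lem:density}\,a) gives $|Z_0|\leq14$ and $|Z_1|\leq9$, which contradicts $|Z|=24$.

\medskip
\emph{Case 2: $d_3\leq3$.} Now (M1) yields $d_5\leq d_4\leq d_3$. From \eqref{eq:CB2} and \eqref{eq:d3} we obtain $d_5\geq2$ and
\begin{equation*}
\tfrac52d_3\leq h(2)\leq2d_3+1.
\end{equation*}
It follows that $d_3=d_4=d_5=2$, $h(1)=3$, $h(2)=5$, and $|Z|=12$. Hence $N=24$, and equality holds in Lemma~\ref{lem:density}\,a) for $W=Z$.

Let $U$ be the three-dimensional span of the nodes of $Z$. For $j\notin Z$, let $y_j$ be the orthogonal projection of $x_j$ onto $U$. By the equality statement in Lemma~\ref{lem:density}\,a), the quadratic form
\begin{equation*}
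q_j(x):=6\langle x,y_j\rangle^2-\|x\|^2,\qquad x\in U,
\end{equation*}
vanishes at all nodes of $Z$. The quadratic forms on $U$ with this property form a space of dimension $6-h(2)=1$, so that the $q_j$ are proportional. Each $q_j$ has the eigenvalue $-1$ with multiplicity at least two, and hence they are all equal. Thus, the vectors $y_j$ agree up to sign. The twelve nodes outside $Z$ then lie in a subspace of dimension at most two, spanned by one $y_j$ and $U^\perp$. This contradicts Lemma~\ref{lem:density}\,b).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:24}]
In view of Proposition~\ref{prop:family} and Theorem~\ref{thm:antipodal}, it suffices to show that $n\geq12$ whenever $x_1,\ldots,x_n$ is exact on $\Pol_4$. The associated $n\times n$ matrix $\Pi$ has rank $10$, so that $n\geq10$.

If $n=10$, then $\Pi=I$. The Gram matrix of the nodes is then $G=I+S/\sqrt6$, where $S$ has zero diagonal and off-diagonal entries $\pm1$. The identity $\sum_jx_jx_j^\top=\frac52I$ gives $G^2=\frac52G$, that is, $S^2=9I+\frac{\sqrt6}2S$. This is impossible, since $S^2$ has integer entries.

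If $n=11$, then $I-\Pi$ has rank one and diagonal entries $\frac1{11}$. Hence $I-\Pi=\frac1{11}ss^\top$ with $s\in\{\pm1\}^{11}$. Since $\Pi\mathbf 1=\mathbf 1$, the eleven entries of $s$ sum to zero, which is impossible.
\end{proof}

\section{Proofs for Section \ref{sec:SO3}}\label{app:SO3}
\subsection{Proofs for Section \ref{sec:doubling}}
\begin{proof}[Proof of Proposition~\ref{prop:doubling}]
Let $M$ and $D$ be the matrices with entries $M_{ij}:=(G_{ij})^2$ and $D_{ij}:=\cos(2\theta_i-2\theta_j)$. By \eqref{eq:adm},
\begin{equation}\label{eq:M}
M=I+\tfrac16\mathbf 1\mathbf 1^\top-\tfrac16D.
\end{equation}
The diagonal of $G^2=3G$ gives $M\mathbf 1=3\cdot\mathbf 1$. Thus $D\mathbf 1=0$, and $|\sum_jz_j|^2=\mathbf 1^\top D\mathbf 1=0$.

The matrix $M$ is the Gram matrix of the twelve elements $x_jx_j^\top$ of the ten-dimensional space of symmetric matrices. Its kernel therefore has dimension at least $2$, and it is orthogonal to the eigenvector $\mathbf 1$. By \eqref{eq:M}, every $v\in\ker M$ satisfies $Dv=6v$. The range of $D$ lies in the span of $(\cos2\theta_j)_j$ and $(\sin2\theta_j)_j$. A comparison of dimensions shows that this span equals $\ker M$, so that
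\begin{equation}\label{eq:gale}
\sum_{j=1}^{12}\cos(2\theta_j)\,x_jx_j^\top=\sum_{j=1}^{12}\sin(2\theta_j)\,x_jx_j^\top=0.
\end{equation}

For $u_j:=(\cos\theta_j,\sin\theta_j)^\top$, we have
\begin{equation*}
u_ju_j^\top=\frac12\begin{pmatrix}1+\cos2\theta_j&\sin2\theta_j\\ \sin2\theta_j&1-\cos2\theta_j\end{pmatrix}.
\end{equation*}
Hence, \eqref{eq:tight} and \eqref{eq:gale} imply $\sum_j(x_j\otimes u_j)(x_j\otimes u_j)^\top=\frac32I$ on $\R^8$. The Gram matrix $L$ of the vectors $x_j\otimes u_j$ thus satisfies $L^2=\frac32L$. Its entries are $G_{ij}\cos(\theta_i-\theta_j)$, so that $G'=3I-2L$ and
\begin{equation*}
(G')^2=9I-12L+6L=3G'.
\end{equation*}
Finally, $G'_{ii}=1$ and, for $i\neq j$,
\begin{equation*}
(G'_{ij})^2=\tfrac43\sin^2(\theta_i-\theta_j)\cos^2(\theta_i-\theta_j)=\tfrac13\sin^2(2\theta_i-2\theta_j).
\end{equation*}
Therefore, $(G',2\theta)$ is admissible, and \eqref{eq:powersums} follows by induction.
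\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:triangles}]
Consider the polynomial
\begin{equation*}
E(t):=\prod_{j=1}^{12}(1-z_jt)=1+c_1t+\cdots+c_{12}t^{12}.
\end{equation*}
Since $|z_j|=1$, we have $|c_{12}|=1$ and $c_{12-m}=c_{12}\overline{c_m}$. In particular,
\begin{equation}\label{eq:inversive}
c_m=0\quad\text{if and only if}\quad c_{12-m}=0.
\end{equation}
According to \eqref{eq:powersums}, the coefficients of $t,t^2,t^4,t^8,\ldots$ vanish in the formal power series
\begin{equation}\label{eq:log}
\sum_{r\geq1}\frac{(-1)^{r-1}}r\big(E(t)-1\big)^r=\log E(t)=-\sum_{m\geq1}\frac{t^m}m\sum_{j=1}^{12}z_j^m.
\end{equation}
The coefficients of $t$, $t^2$, and $t^4$ successively give $c_1=c_2=c_4=0$. Then $c_8=c_{10}=c_{11}=0$ by \eqref{eq:inversive}. The coefficient of $t^8$ in \eqref{eq:log} is now $-c_3c_5$, so that $c_3c_5=0$.

If $c_5=0$, then also $c_7=0$, and $E$ is a polynomial in $t^3$. The multiset of the numbers $z_j$ is then invariant under multiplication by $\omega$, which is the assertion.

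Assume that $c_5\neq0$. Then $c_3=c_9=0$ and
\begin{equation*}
E(t)=1+c_5t^5+c_6t^6+c_7t^7+c_{12}t^{12}.
\end{equation*}
The only partition of $16$ into parts from $\{5,6,7,12\}$ is $5+5+6$. The coefficient of $t^{16}$ in \eqref{eq:log} is thus $c_5^2c_6$, and $c_6=0$. The only partitions of $32$ into parts from $\{5,7,12\}$ are $5\cdot5+7$ and $4\cdot5+12$. The coefficient of $t^{32}$ is thus $c_5^4(c_{12}-c_5c_7)$. We conclude that
\begin{equation*}
E(t)=(1+c_5t^5)(1+c_7t^7),
\end{equation*}
so that seven of the numbers $z_j$ are the vertices of a regular heptagon.

Write the corresponding $7\times7$ principal submatrix of $G$ as $I+S/\sqrt3$. After relabeling, \eqref{eq:adm} gives $S_{ij}=\pm\sin\big((i-j)\pi/7\big)$ for $i,j=1,\ldots,7$. Hence,
\begin{equation}\label{eq:traces}
\trace(S)=0,\qquad\trace(S^2)=7\sum_{m=0}^6\sin^2\Big(\frac{m\pi}7\Big)=\frac{49}2.
\end{equation}
Since $G$ has rank $4$, the number $-\sqrt3$ is an eigenvalue of $S$ of multiplicity at least $3$. The entries of $S$ lie in the cyclotomic field $\Q(\e^{2\pi\ii/28})$. The prime $3$ is unramified in this field, so that the field does not contain $\sqrt3$. Consequently, the characteristic polynomial of $S$ is divisible by $(\lambda^2-3)^3$. As $\trace(S)=0$, the seventh eigenvalue is $0$. Then $\trace(S^2)=18$, contrary to \eqref{eq:traces}.
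\end{proof}

\subsection{Proofs for Section \ref{sec:class}}
Changing the sign of a vector $x_j$, or adding a multiple of $\pi$ to an angle $\theta_j$, preserves \eqref{eq:adm}. For a given triangle, we may thus relabel the indices so that it is $\{1,2,3\}$ and
\begin{equation}\label{eq:normal}
\theta_r=\theta_0+\frac{2\pi r}3,\qquad r=1,2,3,
\end{equation}
for some $\theta_0\in\R$. The three inner products within a triangle are $\pm\frac12$, and the sign of their product does not depend on the signs of the vectors. We call the triangle \emph{positive} or \emph{negative} accordingly. In a negative triangle, the signs of the vectors can be chosen so that all three inner products are $-\frac12$. The vectors then sum to zero and span a two-dimensional subspace. The Gram matrix of a positive triangle has the eigenvalues $2,\frac12,\frac12$.

\begin{lemma}\label{lem:positive}
If $T$ is a positive triangle of an admissible pair, then $z_j=z_r$ for some $j\notin T$ and some $r\in T$.
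\end{lemma}
\begin{proof}[Proof of Lemma~\ref{lem:positive}]
Suppose otherwise, and let $T=\{1,2,3\}$ satisfy \eqref{eq:normal}. We shall use the identity
\begin{equation}\label{eq:trig}
\sum_{r=1}^3\sin(\alpha-\theta_r)\sin(\beta-\theta_r)=\tfrac32\cos(\alpha-\beta),\qquad\alpha,\beta\in\R.
\end{equation}
The symmetric bilinear form
\begin{equation*}
b(x,y):=2\sum_{r=1}^3\langle x,x_r\rangle\langle y,x_r\rangle-\langle x,y\rangle
\end{equation*}
on $\R^4$ has the eigenvalues $3,0,0,-1$. The set $\{x:b(x,x)=0\}$ is therefore a union of two hyperplanes, and $b$ vanishes identically on each of them. For $j\notin T$, the relations \eqref{eq:adm} and \eqref{eq:trig} give $b(x_j,x_j)=\frac23\cdot\frac32-1=0$. Hence, one of the hyperplanes contains at least five of the nine vectors $x_4,\ldots,x_{12}$.

Let $j\neq k$ be the indices of two of these five vectors. The equation $b(x_j,x_k)=0$ reads
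\begin{equation}\label{eq:signs}
\pm\frac1{\sqrt3}\sin(\theta_j-\theta_k)=\frac23\sum_{r=1}^3s_r\sin(\theta_j-\theta_r)\sin(\theta_k-\theta_r)
\end{equation}
with suitable signs $s_r\in\{\pm1\}$.

Assume that some $s_r$ differs from the other two signs, and put $\alpha:=\theta_j-\theta_r$ and $\beta:=\theta_k-\theta_r$. By \eqref{eq:trig}, the right-hand side of \eqref{eq:signs} equals, up to sign,
\begin{equation*}
\cos(\alpha-\beta)-\tfrac43\sin\alpha\sin\beta=\cos\alpha\cos\beta-\tfrac13\sin\alpha\sin\beta.
\end{equation*}
For some $\varepsilon\in\{\pm1\}$, we thus have
\begin{align*}
0&=3\cos\alpha\cos\beta-\sin\alpha\sin\beta-\varepsilon\sqrt3\sin(\alpha-\beta)\\
&=\big(\sqrt3\cos\alpha-\varepsilon\sin\alpha\big)\big(\sqrt3\cos\beta+\varepsilon\sin\beta\big).
\end{align*}
Then $\alpha$ or $\beta$ is congruent to $\pm\pi/3$ modulo $\pi$. This means that $z_j$ or $z_k$ equals $\omega^{\pm1}z_r\in\{z_1,z_2,z_3\}$, which we have excluded.

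Hence $s_1=s_2=s_3$. Now \eqref{eq:trig} and \eqref{eq:signs} give $\sin^2(\theta_j-\theta_k)=3\cos^2(\theta_j-\theta_k)$, that is, $z_j/z_k\in\{\omega,\omega^2\}$. This holds for any two of the five indices. But at most three complex numbers can have all their pairwise quotients in $\{\omega,\omega^2\}$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:coplanar}]
Suppose that all triangles are positive, and take a partition into four triangles from Proposition~\ref{prop:triangles}. The sets of values $z_j$ of two triangles are either disjoint or equal. By Lemma~\ref{lem:positive}, each of the four triangles has the same set of values as another one. We can therefore group them into two pairs with equal sets of values.

Consider one such pair, with vectors $y_1,y_2,y_3$ and $y_1',y_2',y_3'$, where $y_r$ and $y_r'$ belong to the same value. By \eqref{eq:adm}, we have $\langle y_r,y_r'\rangle=0$, and the other inner products between these six vectors are $\pm\frac12$. Choose the signs so that $y_1$ has inner product $\frac12$ with $y_2,y_2',y_3,y_3'$, and so that $\langle y_1',y_2\rangle=\frac12$.

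Any selection of one vector from each of the sets $\{y_r,y_r'\}$ is a triangle, and is hence positive. The triangles containing $y_1$ show that all inner products between $\{y_2,y_2'\}$ and $\{y_3,y_3'\}$ are $\frac12$. Those containing $y_1'$ and $y_2$ give $\langle y_1',y_3\rangle=\langle y_1',y_3'\rangle=\frac12$. Finally, the triangle $y_1',y_2',y_3$ gives $\langle y_1',y_2'\rangle=\frac12$.

The Gram matrix of the six vectors is thus $I+\frac12A$, where $A$ is the adjacency matrix of the octahedron. Since $A$ has the eigenvalues $4,0,0,0,-2,-2$, the matrix
\begin{equation*}
\sum_{r=1}^3\big(y_ry_r^\top+y_r'{y_r'}^{\top}\big)
\end{equation*}
has the eigenvalues $3,1,1,1$. The same holds for the second pair of triangles. The sum of the two matrices therefore has an eigenvalue at least $4$, which contradicts \eqref{eq:tight}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
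One direction is Proposition~\ref{prop:family}. Conversely, by Theorem~\ref{thm:antipodal} and Section~\ref{sec:angles}, a $5$-design with $24$ points has the form $\pm x_1,\ldots,\pm x_{12}$, where the Gram matrix of $x_1,\ldots,x_{12}$ belongs to an admissible pair $(G,\theta)$. By Proposition~\ref{prop:coplanar}, we may assume that $\{1,2,3\}$ is a negative triangle satisfying \eqref{eq:normal}. After changing signs and applying an orthogonal transformation, we have
\begin{equation*}
x_r=(\omega^r,0)\in\C^2,\qquad r=1,2,3.
\end{equation*}
The points $\pm x_1,\pm x_2,\pm x_3$ form the hexagon in \eqref{eq:family} with $k=0$ and $a_0=1$.

Equality holds in Lemma~\ref{lem:density}\,b) for $x_1,\ldots,x_{12}$ and the subspace $\C\times\{0\}$. Hence, there are real numbers $\varphi_j$ and $\psi_j$ with
\begin{equation}\label{eq:xj}
x_j=\Big(\sqrt{\tfrac13}\,\e^{\ii\varphi_j},\ \sqrt{\tfrac23}\,\e^{\ii\psi_j}\Big),\qquad j=4,\ldots,12.
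\end{equation}
Condition \eqref{eq:adm} for $G_{jr}$ says that $\cos^2(\varphi_j-\frac{2\pi r}3)=\sin^2(\theta_j-\theta_0-\frac{2\pi r}3)$, or equivalently
\begin{equation*}
\operatorname{Re}\Big(\big(\e^{2\ii\varphi_j}+\e^{2\ii(\theta_j-\theta_0)}\big)\omega^{-2r}\Big)=0,\qquad r=1,2,3.
\end{equation*}
Thus $\e^{2\ii\varphi_j}=-\e^{2\ii(\theta_j-\theta_0)}$, and $\varphi_j-\varphi_k\equiv\theta_j-\theta_k$ modulo $\pi$ for $j,k\geq4$. For distinct $j,k\geq4$, condition \eqref{eq:adm} now becomes
\begin{equation*}
\tfrac13\cos(\varphi_j-\varphi_k)+\tfrac23\cos(\psi_j-\psi_k)=\pm\tfrac1{\sqrt3}\sin(\varphi_j-\varphi_k),
\end{equation*}
that is, $\cos(\psi_j-\psi_k)=\cos(\varphi_j-\varphi_k\mp\frac{2\pi}3)$. In terms of $A_j:=\e^{\ii(\psi_j-\varphi_j)}$ and $B_j:=\e^{\ii(\psi_j+\varphi_j)}$, this means
\begin{equation}\label{eq:AB}
A_j/A_k\in\{\omega,\omega^2\}\quad\text{or}\quad B_j/B_k\in\{\omega,\omega^2\},\qquad j\neq k.
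\end{equation}

In particular, any two indices $j,k\geq4$ satisfy $A_j^3=A_k^3$ or $B_j^3=B_k^3$. It follows that one of the two families $(A_j^3)_j$ and $(B_j^3)_j$ is constant. Indeed, if $A_j^3\neq A_k^3$, then every $A_l^3$ differs from at least one of these two numbers, so that $B_l^3=B_j^3=B_k^3$.

Complex conjugation of the second coordinate fixes $x_1,x_2,x_3$ and replaces $(A_j,B_j)$ by $(\overline{B_j},\overline{A_j})$. We may thus assume that $A_j^3$ is constant. After multiplying the second coordinate by a complex number of modulus one, we have $A_j\in\{1,\omega,\omega^2\}$ for all $j\geq4$.

If $A_j=A_k$ with $j\neq k$, then \eqref{eq:AB} gives
\begin{equation}\label{eq:hexagon}
\e^{2\ii(\varphi_j-\varphi_k)}=B_j/B_k\in\{\omega,\omega^2\}.
\end{equation}
Each of the three possible values of $A_j$ therefore occurs at most three times. As there are nine indices, each occurs exactly three times. For the three indices with $A_j=\omega^m$, where $m\in\{1,2,3\}$, formula \eqref{eq:xj} reads $x_j=\e^{\ii\varphi_j}v_m$. By \eqref{eq:hexagon}, the six numbers $\pm\e^{\ii\varphi_j}$ are the vertices of a regular hexagon. Hence, the design is of the form \eqref{eq:family}.
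\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:SO3}]
Identify $w\in\C^2$ with the quaternion $q=w_1+\mathrm{j}w_2$. For $q\in\S^3$, let $R_q$ be the rotation $p\mapsto qp\overline q$ of the imaginary quaternions. The entries of $R_q$ and the constant $1$ span the restriction of $\Pol_2$ to $\S^3$, and their pairwise products span that of $\Pol_4$. Thus, $R_{q_1},\ldots,R_{q_n}$ is a $2$-design if and only if $\pm q_1,\ldots,\pm q_n$ is a spherical $5$-design. Corollary~\ref{cor:24} gives the first claim.

Scalar multiplication on $\C^2$ is right multiplication of quaternions. A hexagon $\{q\zeta:\zeta^6=1\}$ therefore corresponds to $\{R_q,R_qC,R_qC^2\}$, where $C$ is the rotation by $2\pi/3$ about $e:=\ii$. The map $q\mapsto R_qe$ is the Hopf map \eqref{eq:hopf} followed by an isometry. Hence, the sets $X(a)$ correspond to the families \eqref{eq:cosets} with one fixed axis and one fixed tetrahedron. The group $\OOO(4)$ acts on $\SO(3)$ by the maps $R\mapsto URV$ and $R\mapsto UR^{-1}V$ with $U,V\in\SO(3)$. The maps of the first kind produce all axes and all inscribed regular tetrahedra, and the second claim follows from Theorem~\ref{thm:main}.
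\end{proof}

\section{Proofs for Section \ref{sec:energy}}\label{app:energy}
\begin{proof}[Proof of Corollary~\ref{cor:universal}]
Suppose that $X$ is a universally optimal set of $24$ points. The function $(1+t)^5$ has strictly positive Gegenbauer coefficients in the degrees $0,\ldots,5$. Since $5$-designs with $24$ points exist, they are exactly the minimizers of the associated energy, cf.~\cite{CCEK}. By Theorem~\ref{thm:main}, we may assume that $X=X(a)$.

Comparing $X$ with the $24$-cell for the functions $(1+t)^k$ and letting $k\to\infty$, we see that distinct points of $X$ have inner product at most $\frac12$. The inner products between two different hexagons of $X(a)$ are the numbers $\cos(\delta+m\pi/3)/\sqrt3$, $m=0,\ldots,5$, for some $\delta\in\R$. They are all at most $\frac12$ only if $\delta\equiv\pi/6$ modulo $\pi/3$, and then they lie in $\{0,\pm\frac12\}$.

Thus, $\sqrt2X$ generates a root lattice of rank $4$ with at least $24$ roots. The only such lattice is $D_4$, so that $X$ is the $24$-cell. This contradicts the theorem of \cite{CCEK} that the $24$-cell is not universally optimal.
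\end{proof}

\end{document}
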